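\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\B}{{\mathcal B}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Tr}{\operatorname{Tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{The weak multiplicativity problem for quantum channels and separable states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The maximal output norm of a quantum channel is not multiplicative
under tensor products. The weak multiplicativity problem, which goes
back to Harrow and Montanaro, asks whether it is multiplicative up to
a universal exponent. Montanaro proved such bounds for random
channels, and Lancien and Winter obtained exponential decay in
general, at a rate depending on the dimension. We solve the problem,
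with the optimal exponent $1/2$. If $h(M)$ denotes the largest
expectation of $M$ in a product state of a $k$-partite system, we show
that
\[
h(M_1\otimes\cdots\otimes M_n)\leq h(M_1^2)^{1/2}\cdots h(M_n^2)^{1/2}
\]
for all self-adjoint operators $M_1,\ldots,M_n$. We deduce a threshold
parallel repetition theorem for unentangled provers and a
dimension-free lower bound for entanglement cost. We also show that,
for three-player XOR games with pairwise independent questions, the
classical bias is at least a quarter of the eighth power of the
entangled bias. The proof combines a spectral radius estimate with the
asymptotic commutativity of averages over many copies of a system.
\end{abstract}

\maketitle

\section{Introduction}

In 2000 Amosov, Holevo and Werner \cite{AHW} conjectured that the
maximal output $p$-norm of a quantum channel is multiplicative under
tensor products. Here a channel is a completely positive trace
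preserving map $\Phi$ between matrix algebras, and
\[
\nu_p(\Phi):=\max\{\|\Phi(\rho)\|_p:\ \rho\geq 0,\ \Tr\rho=1\}\,,
\quad 1<p\leq\infty\,,
\]
where $\|\cdot\|_p$ is the Schatten norm. The conjecture was disproved
for large $p$ by Werner and Holevo \cite{WH}, and for every $p>1$ by
Hayden and Winter \cite{HW}. Hastings \cite{Has} then disproved the
corresponding additivity conjecture for the von Neumann entropy. In
the examples of \cite{HW}, $\nu_p(\Phi\otimes\overline{\Phi})$ is
comparable to $\nu_p(\Phi)$ rather than to its square. These examples
involve two channels, and they do not say how much larger the
violation can become when many channels are used together.

The case $p=\infty$ is a question about product states. Let
$H_1,\ldots,H_k$ be complex Hilbert spaces, which we call the
\emph{parties}. For a bounded self-adjoint operator $M$ on
$H_1\otimes\cdots\otimes H_k$, put
\begin{equation}\label{eq:h}
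h(M):=\sup\{\langle M\xi,\xi\rangle:\
\xi=\xi_1\otimes\cdots\otimes\xi_k\,,\ \xi_j\in H_j\,,\ \|\xi_j\|=1\}\,.
\end{equation}
This is the support function of the set of separable states, often
denoted by $h_{\rm Sep}$. Suppose that $M_s$ acts on
$H_{s,1}\otimes\cdots\otimes H_{s,k}$, for $1\leq s\leq n$. We regard
$M_1\otimes\cdots\otimes M_n$ as an operator on a system with the $k$
parties
\begin{equation}\label{eq:parties}
\mathbf{H}_j:=H_{1,j}\otimes\cdots\otimes H_{n,j}\,,\quad 1\leq j\leq k\,.
\end{equation}
Each party may therefore entangle its own $n$ systems, and
$h(M^{\otimes n})$ can exceed $h(M)^n$. For $k=2$ and $M$ the range
projection of a Stinespring isometry of $\Phi$, one has
$h(M)=\nu_\infty(\Phi)$. For general $0\leq M\leq 1$, the number $h(M)$
is the largest probability with which $k$ unentangled provers can pass
the test $M$ (cf.\ \cite{HM}).

The \emph{weak multiplicativity problem} (cf.\ \cite{HM}, \cite{Mo} and
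\cite{LW}) asks whether there is a universal constant $c>0$ such that
\begin{equation}\label{eq:weak}
h(M^{\otimes n})\leq h(M)^{cn}\,,\quad 0\leq M\leq 1\,,\ n\geq 1\,.
\end{equation}
Montanaro \cite{Mo} proved estimates of this form for projections onto
random subspaces, by comparing $h(M)$ with the norm of the partial
transpose of $M$. Fukuda and Nechita \cite{FN} developed this approach
further. Christandl, Schuch and Winter \cite{CSW} obtained
dimension-free decay for the projection onto the antisymmetric
subspace. For an arbitrary test with $h(M)<1$, Lancien and Winter
\cite{LW} proved exponential decay, but their rate tends to zero as the
dimension grows.

We show that (\ref{eq:weak}) holds with $c=1/2$. The factors may be
different, and the number of parties is arbitrary.

\begin{theorem}\label{th:main}
Let $k,n\geq 1$ and, for $1\leq s\leq n$, let $M_s$ be a bounded
self-adjoint operator on $H_{s,1}\otimes\cdots\otimes H_{s,k}$. Then
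\begin{equation}\label{eq:main}
h(M_1\otimes\cdots\otimes M_n)\leq \prod_{s=1}^n h(M_s^2)^{1/2}\,.
\end{equation}
In particular, if $0\leq M\leq 1$, then
$h(M^{\otimes n})\leq h(M)^{n/2}$ for all $n\geq 1$.
\end{theorem}

The exponent $1/2$ is best possible (Proposition \ref{prop:sharp}). For
channels, the theorem gives
\[
\nu_\infty(\Phi_1\otimes\cdots\otimes\Phi_n)\leq
\prod_{s=1}^n\nu_\infty(\Phi_s)^{1/2}\,,
\]
as well as weak multiplicativity of $\nu_p$ for every $p>1$ (Corollary
\ref{cor:channels}). Thus, for $p=\infty$, no number of copies can
improve on the loss of a factor two in the exponent that is already
seen with two copies.

The theorem also shows that unentangled provers who take $n$ copies of
a test obey the Chernoff bound, with half of the usual exponent
(Corollary \ref{cor:threshold}). Harrow and Montanaro \cite{HM} achieved
error reduction for such provers by first modifying the verifier. Our
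estimate applies to the original test.

Furthermore, we prove that the entanglement cost of a state is at least
the square of its trace distance from the separable states (Corollary
\ref{cor:faithful}). For the antisymmetric state we improve the lower
bounds of \cite{CSW}, and we determine the limit of its regularized
relative entropy of entanglement as the dimension grows (Corollary
\ref{cor:antisym}).

Our last application concerns Grothendieck-type inequalities for XOR
games. With three players, the ratio of the entangled bias $\beta^*$ to
the classical bias $\beta$ is unbounded \cite{PW}. Bri\"et and Vidick
\cite{BV} asked whether $\beta$ can tend to zero while $\beta^*$ stays
bounded below. Bannink, Bri\"et, Buhrman, Labib and Lee \cite{BBBLL}
ruled this out for games with independent questions, and for line games
over a fixed finite field. Theorem \ref{th:xor} rules it out for all
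$k$-player games in which any $k-1$ of the questions are independent.
For three players this contains both of the preceding classes, and the
estimate is
\[
\beta\geq \tfrac14(\beta^*)^8\,.
\]

All logarithms are natural. We write $\B(H)$ for the bounded operators
on $H$, and $[L]$ for $\{1,\ldots,L\}$.

\section{Proof of weak multiplicativity}

We will give each party $L$ copies of its system, and let the operator
act on one randomly chosen copy for each party. This does not decrease
the quantity to be estimated. The norm of the resulting average can be
bounded using only vectors that are products over the index $s$. When
$L$ is large, each factor of such a vector behaves, on most choices of
copies, like a separable state of the $k$ parties.

Until the proof of Theorem \ref{th:main} at the end of this section,
all Hilbert spaces are finite dimensional.

The first lemma says that the spectral radius of an operator is at most
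its norm with respect to the projective tensor norm. Averages of tensor
powers are used in a related way in the study of the joint spectral
radius (see e.g., \cite{BN}).

\begin{lemma}\label{lem:spectral}
Let $V_1,\ldots,V_n$ be Hilbert spaces and let $\Omega$ be a finite
nonempty set. For $s\in[n]$ and $\omega\in\Omega$, let
$X_{s,\omega}\in\B(V_s)$ be self-adjoint. Put
\[
Y:=\frac1{|\Omega|}\sum_{\omega\in\Omega}
X_{1,\omega}\otimes\cdots\otimes X_{n,\omega}\,,\qquad
\kappa:=\sup\ \frac1{|\Omega|}\sum_{\omega\in\Omega}\,
\prod_{s=1}^n\|X_{s,\omega}\varphi_s\|\,,
\]
where the supremum is over all unit vectors $\varphi_s\in V_s$. Then
$\|Y\|\leq\kappa$.
\end{lemma}

\begin{proof}
By homogeneity, arbitrary vectors $\varphi_s\in V_s$ satisfy
\begin{equation}\label{eq:onestep}
\frac1{|\Omega|}\sum_{\omega\in\Omega}\,\prod_{s=1}^n
\|X_{s,\omega}\varphi_s\|\leq\kappa\prod_{s=1}^n\|\varphi_s\|\,.
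\end{equation}
Let $\varphi=\varphi_1\otimes\cdots\otimes\varphi_n$ and $r\geq 1$.
Expanding $Y^r$ and using the triangle inequality, we get
\begin{equation}\label{eq:powers}
\|Y^r\varphi\|\leq\frac1{|\Omega|^r}\sum_{\omega_1,\ldots,\omega_r}\,
\prod_{s=1}^n\|X_{s,\omega_r}\cdots X_{s,\omega_1}\varphi_s\|
\leq\kappa^r\|\varphi\|\,.
\end{equation}
The second inequality comes from applying (\ref{eq:onestep}) to the sum
over $\omega_r$, then to the sum over $\omega_{r-1}$, and so on.

Since $Y$ is self-adjoint, it has a unit eigenvector $\eta$ whose
eigenvalue has modulus $\|Y\|$. Elementary tensors span
$V_1\otimes\cdots\otimes V_n$, so we can choose $\varphi$ as above with
$\langle\varphi,\eta\rangle\neq 0$. By (\ref{eq:powers}),
\[
\|Y\|^r\,|\langle\varphi,\eta\rangle|=|\langle Y^r\varphi,\eta\rangle|
\leq\kappa^r\|\varphi\|\,,\quad r\geq 1\,.
\]
Take $r$-th roots and let $r\rightarrow\infty$.
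\end{proof}

Given parties $H_1,\ldots,H_k$ and an integer $L\geq 1$, set
\[
V^{(L)}:=H_1^{\otimes L}\otimes\cdots\otimes H_k^{\otimes L}\,.
\]
For $N\in\B(H_1\otimes\cdots\otimes H_k)$ and
$i=(i_1,\ldots,i_k)\in[L]^k$, let $N^{(i)}\in\B(V^{(L)})$ be the operator
that acts as $N$ on the copies numbered $i_1,\ldots,i_k$ of
$H_1,\ldots,H_k$, respectively, and as the identity on the other
copies. The map $N\mapsto N^{(i)}$ is a unital $*$-homomorphism. Put
\[
\overline{N}_L:=\frac1{L^k}\sum_{i\in[L]^k}N^{(i)}\,.
\]

The next lemma is a known form of the quantum de Finetti theorem (cf.\
St{\o}rmer \cite{St}, Raggio and Werner \cite{RW}, and Doherty, Parrilo
and Spedalieri \cite{DPS}). We include a short proof.

\begin{lemma}\label{lem:meanfield}
If $N\geq 0$, then $\limsup_{L\rightarrow\infty}\|\overline{N}_L\|\leq h(N)$.
\end{lemma}

\begin{proof}
Let $\mathcal{Q}$ be the C$^*$-algebra of bounded sequences $(z_L)_L$,
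with $z_L\in\B(V^{(L)})$, modulo the sequences that tend to zero in
norm. The class of $(z_L)_L$ has norm $\limsup_L\|z_L\|$.

For $x\in\B(H_j)$, let $\theta_{j,L}(x)$ be the average of the $L$
operators obtained by letting $x$ act on one copy of $H_j$. Let
$\theta_j(x)\in\mathcal{Q}$ be the class of $(\theta_{j,L}(x))_L$. The
map $\theta_j$ is linear, unital and positive. Operators acting on
different copies commute, so
\[
\|[\theta_{j,L}(x),\theta_{j,L}(y)]\|\leq\frac2L\|x\|\|y\|\,,
\]
and $\theta_{j,L}(x)$ commutes with $\theta_{j',L}(y)$ when $j\neq j'$.
Hence the ranges of $\theta_1,\ldots,\theta_k$ generate a commutative
unital C$^*$-subalgebra $\mathcal{C}$ of $\mathcal{Q}$.

Write $N=\sum_\alpha x_{\alpha,1}\otimes\cdots\otimes x_{\alpha,k}$ as a
finite sum. The class of $(\overline{N}_L)_L$ is the positive element
\[
z=\sum_\alpha\theta_1(x_{\alpha,1})\cdots\theta_k(x_{\alpha,k})\in\mathcal{C}\,.
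\]
Choose a character $\chi$ of $\mathcal{C}$ with $\chi(z)=\|z\|$. Each
$f_j:=\chi\circ\theta_j$ is a state on $\B(H_j)$, and is therefore a
convex combination of vector states. It follows that
\[
\|z\|=\chi(z)=(f_1\otimes\cdots\otimes f_k)(N)\leq h(N)\,. \qedhere
\]
\end{proof}

Lemma \ref{lem:meanfield} bounds the average of
$\langle N^{(i)}\varphi,\varphi\rangle$ over $i$. We need the stronger
fact that almost every term obeys nearly the same bound. The counting
argument below is the one used by Erd\H{o}s \cite{Er} to find complete
$k$-partite hypergraphs in dense hypergraphs.

\begin{lemma}\label{lem:few}
Let $N\geq 0$ and $\varepsilon,\delta>0$. There is $L_0$ such that, for
every $L\geq L_0$ and every unit vector $\varphi\in V^{(L)}$, the set
\[
E:=\{i\in[L]^k:\ \langle N^{(i)}\varphi,\varphi\rangle>h(N)+\varepsilon\}
\]
has at most $\delta L^k$ elements.
\end{lemma}

\begin{proof}
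By Lemma \ref{lem:meanfield}, we can fix $m$ such that
$\|\overline{N}_m\|\leq h(N)+\varepsilon$. If
$I_1,\ldots,I_k\subseteq[L]$ each have $m$ elements, then the average of
$N^{(i)}$ over $I_1\times\cdots\times I_k$ is unitarily equivalent to
$\overline{N}_m\otimes 1$. Its expectation in $\varphi$ is at most
$h(N)+\varepsilon$. Consequently,
\begin{equation}\label{eq:nobox}
I_1\times\cdots\times I_k\not\subseteq E\,.
\end{equation}

Let $u_{j,l}$, for $j\in[k]$ and $l\in[m]$, be independent uniformly
distributed elements of $[L]$. For $0\leq t\leq k$, let $p_t$ be the
probability that
\[
(u_{1,l_1},\ldots,u_{t,l_t},u_{t+1,1},\ldots,u_{k,1})\in E
\quad\text{for all } l_1,\ldots,l_t\in[m]\,.
\]
Thus $p_0=|E|/L^k$. Let $1\leq t\leq k$, and condition on all the
$u_{j,l}$ with $j\neq t$. If $q$ is the conditional probability of the
event defining $p_{t-1}$, then the event defining $p_t$ has conditional
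probability $q^m$. By Jensen's inequality,
$p_t=\E(q^m)\geq(\E q)^m=p_{t-1}^m$. Hence
\[
p_k\geq(|E|/L^k)^{m^k}\,.
\]

By (\ref{eq:nobox}), the event defining $p_k$ can occur only if
$u_{j,l}=u_{j,l'}$ for some $j$ and some $l\neq l'$. Therefore
$p_k\leq km^2/L$, and
\[
\frac{|E|}{L^k}\leq\left(\frac{km^2}{L}\right)^{1/m^k}.
\]
The right-hand side does not depend on $\varphi$ and tends to zero as
$L\rightarrow\infty$.
\end{proof}

\begin{prop}\label{prop:approx}
Let $M_1,\ldots,M_n$ be as in Theorem \ref{th:main}, with all the spaces
$H_{s,j}$ finite dimensional. Then, for all $\varepsilon,\delta>0$,
\begin{equation}\label{eq:approx}
h(M_1\otimes\cdots\otimes M_n)\leq
\prod_{s=1}^n\big(h(M_s^2)+\varepsilon\big)^{1/2}
+n\delta\prod_{s=1}^n\|M_s\|\,.
\end{equation}
\end{prop}

\begin{proof}
Choose $L$ so large that the conclusion of Lemma \ref{lem:few} holds for
each of the positive operators $M_1^2,\ldots,M_n^2$. Put
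\[
V_s:=H_{s,1}^{\otimes L}\otimes\cdots\otimes H_{s,k}^{\otimes L}\,,\qquad
Y:=\frac1{L^k}\sum_{i\in[L]^k}M_1^{(i)}\otimes\cdots\otimes M_n^{(i)}\,.
\]
Note that the same index $i$ occurs in all $n$ factors. We estimate
$\|Y\|$ from below and from above.

With $\mathbf{H}_j$ as in (\ref{eq:parties}), reordering the tensor
factors identifies
\[
V_1\otimes\cdots\otimes V_n\quad\text{with}\quad
\mathbf{H}_1^{\otimes L}\otimes\cdots\otimes\mathbf{H}_k^{\otimes L}\,.
\]
Under this identification $M_1^{(i)}\otimes\cdots\otimes M_n^{(i)}$
becomes $\mathbf{M}^{(i)}$, where
$\mathbf{M}:=M_1\otimes\cdots\otimes M_n$. Given unit vectors
$\xi_j\in\mathbf{H}_j$, set $\xi=\xi_1\otimes\cdots\otimes\xi_k$ and
$\Xi=\xi_1^{\otimes L}\otimes\cdots\otimes\xi_k^{\otimes L}$. For every
$i$ we have
$\langle\mathbf{M}^{(i)}\Xi,\Xi\rangle=\langle\mathbf{M}\xi,\xi\rangle$.
Averaging over $i$ and taking the supremum over $\xi$, we obtain
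\begin{equation}\label{eq:lower}
h(\mathbf{M})\leq\|Y\|\,.
\end{equation}

Next, let $\varphi_s\in V_s$ be arbitrary unit vectors. Since
\[
\|M_s^{(i)}\varphi_s\|^2=\langle(M_s^2)^{(i)}\varphi_s,\varphi_s\rangle\,,
\]
Lemma \ref{lem:few} gives sets $E_s\subseteq[L]^k$, each with at most
$\delta L^k$ elements, such that
\[
\|M_s^{(i)}\varphi_s\|\leq\big(h(M_s^2)+\varepsilon\big)^{1/2}\,,\quad
i\notin E_s\,.
\]
For $i\in E_1\cup\cdots\cup E_n$ we use the bounds
$\|M_s^{(i)}\varphi_s\|\leq\|M_s\|$. This yields
\[
\frac1{L^k}\sum_{i\in[L]^k}\prod_{s=1}^n\|M_s^{(i)}\varphi_s\|\leq
\prod_{s=1}^n\big(h(M_s^2)+\varepsilon\big)^{1/2}
+n\delta\prod_{s=1}^n\|M_s\|\,.
\]
By Lemma \ref{lem:spectral}, applied with $\Omega=[L]^k$, the right-hand
side is an upper bound for $\|Y\|$. Together with (\ref{eq:lower}), this
proves (\ref{eq:approx}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
In finite dimensions, (\ref{eq:main}) follows by letting $\varepsilon$
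and $\delta$ tend to zero in Proposition \ref{prop:approx}.

In general, it suffices by density to test
$M_1\otimes\cdots\otimes M_n$ on $\xi_1\otimes\cdots\otimes\xi_k$, where
each $\xi_j$ is a unit vector in
$F_{1,j}\otimes\cdots\otimes F_{n,j}$ and the subspaces
$F_{s,j}\subseteq H_{s,j}$ are finite dimensional. Let $P_s$ be the
projection onto $F_{s,1}\otimes\cdots\otimes F_{s,k}$. Replacing each
$M_s$ by its compression to this subspace does not change the
expectation in question. Moreover,
$(P_sM_sP_s)^2\leq P_sM_s^2P_s$, so it does not increase $h(M_s^2)$. The
finite dimensional case now gives (\ref{eq:main}).

Finally, if $0\leq M\leq 1$, then $M^2\leq M$, and hence
$h(M^2)\leq h(M)$.
\end{proof}

\section{Applications}

From now on all Hilbert spaces are finite dimensional. We begin with
channels.

\begin{cor}\label{cor:channels}
Let $\Phi_1,\ldots,\Phi_n$ be channels and let $1<p\leq\infty$. Then
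\[
\nu_p(\Phi_1\otimes\cdots\otimes\Phi_n)\leq
\prod_{s=1}^n\nu_p(\Phi_s)^{(1-1/p)/2}\,.
\]
\end{cor}

\begin{proof}
Write a channel as $\Phi(\rho)=\Tr_{H_2}(W\rho W^*)$, where $W$ is an
isometry into $H_1\otimes H_2$. By convexity,
$\nu_\infty(\Phi)$ is attained on a pure input $\psi$. Therefore
\[
\nu_\infty(\Phi)=\max_{\psi,\xi_1,\xi_2}
|\langle W\psi,\xi_1\otimes\xi_2\rangle|^2
=\max_{\xi_1,\xi_2}\|W^*(\xi_1\otimes\xi_2)\|^2=h(WW^*)\,,
\]
where the maxima are over unit vectors. The tensor product of such
isometries for $\Phi_1,\ldots,\Phi_n$ represents the product channel.
Thus Theorem \ref{th:main}, applied to their range projections, proves
the case $p=\infty$.

For $p<\infty$, every density matrix $\rho$ satisfies
$\|\rho\|_\infty\leq\|\rho\|_p\leq\|\rho\|_\infty^{1-1/p}$. Use the second
inequality for the product channel and the first for each factor.
\end{proof}

\begin{rem}\rm
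The von Neumann entropy satisfies $S(\rho)\geq-\log\|\rho\|_\infty$.
Hence every output of $\Phi^{\otimes n}$ has entropy at least
$-\frac n2\log\nu_\infty(\Phi)$. We do not obtain a lower bound by a
universal multiple of the minimal output von Neumann entropy of $\Phi$
itself.
\end{rem}

Let $P_d$ be the projection onto the antisymmetric subspace of
$\mathbb{C}^d\otimes\mathbb{C}^d$, where $d\geq 2$. The lower bound in the
next proposition is the well-known two-copy example (cf.\ \cite{VW} and
\cite{GHP}).

\begin{prop}\label{prop:sharp}
We have $h(P_d)=1/2$ and, for every even $n$,
\begin{equation}\label{eq:anti}
\left(\frac{d-1}{2d}\right)^{n/2}\leq h(P_d^{\otimes n})\leq 2^{-n/2}\,.
\end{equation}
Consequently, the largest constant $c$ for which (\ref{eq:weak}) holds
is $c=1/2$, even for $k=2$.
\end{prop}

\begin{proof}
For unit vectors $\xi,\eta\in\mathbb{C}^d$, the expectation of $P_d$ in
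$\xi\otimes\eta$ is $(1-|\langle\xi,\eta\rangle|^2)/2$. Hence
$h(P_d)=1/2$, and the upper bound follows from Theorem \ref{th:main}.

For $n=2$, give each party the vector
$\zeta=d^{-1/2}\sum_l e_l\otimes e_l$. Since $P_d$ is a real symmetric
projection, the expectation of $P_d\otimes P_d$ in this state is
\begin{equation}\label{eq:twocopy}
d^{-2}\Tr(P_dP_d^{t})=\frac{d-1}{2d}\,.
\end{equation}
Tensor powers of this state give the lower bound for all even $n$. If
(\ref{eq:weak}) holds with constant $c$, then
$(d-1)/(2d)\leq 2^{-2c}$ for every $d$, so $c\leq 1/2$.
\end{proof}

Let $0\leq M\leq 1$ be a test. When it is performed on $n$ systems, the
event that at least $\tau n$ of the tests are passed corresponds to the
operator
\[
M_{n,\tau}:=\sum_{\substack{S\subseteq[n]\\|S|\geq\tau n}}M_S\,,
\]
where $M_S$ has $M$ in the tensor positions belonging to $S$ and $1-M$
in the others.

\begin{cor}\label{cor:threshold}
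Suppose that $h(M)\leq q$, where $0<q<\tau\leq 1$. Then
\[
h(M_{n,\tau})\leq\exp\left(-\frac n2\Big(\tau\log\frac\tau q
+(1-\tau)\log\frac{1-\tau}{1-q}\Big)\right),
\]
with the convention $0\log 0=0$.
\end{cor}

\begin{proof}
Let $\lambda\geq 0$ and put $N=(1-M)+e^\lambda M$. Then
\[
N^{\otimes n}=\sum_{S\subseteq[n]}e^{\lambda|S|}M_S\geq
e^{\lambda\tau n}M_{n,\tau}\,.
\]
Since $M^2\leq M$, we have $N^2\leq 1+(e^{2\lambda}-1)M$. Theorem
\ref{th:main} therefore gives
\[
h(M_{n,\tau})\leq
\left(e^{-2\lambda\tau}(1-q+qe^{2\lambda})\right)^{n/2}.
\]
If $\tau<1$, take $e^{2\lambda}=\tau(1-q)/(q(1-\tau))$. If $\tau=1$, let
$\lambda\rightarrow\infty$.
\end{proof}

We turn to entanglement measures. A state is \emph{separable} if it is
a convex combination of product vector states of the $k$ parties. The
relative entropy of entanglement and its regularization are
\[
E_R(\rho):=\min_{\sigma\ {\rm separable}}D(\rho\|\sigma)\,,\qquad
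E_R^\infty(\rho):=\lim_{n\rightarrow\infty}\frac1nE_R(\rho^{\otimes n})\,,
\]
where $D(\rho\|\sigma)=\Tr\rho(\log\rho-\log\sigma)$. The limit exists
because $E_R$ is subadditive. For $k=2$, the entanglement cost
$E_C$ is the regularized entanglement of formation \cite{HHT}, and the
entanglement of formation dominates $E_R$ \cite{VP}. Hence
\begin{equation}\label{eq:cost}
E_C(\rho)\geq E_R^\infty(\rho)\,.
\end{equation}
Define also
\begin{equation}\label{eq:EM}
E_M(\rho):=\sup_{N>0}\big(\Tr\rho\log N-\log h(N)\big)\,,
\end{equation}
where $N$ runs over the positive invertible operators. This is the
variational expression for the measured relative entropy of
entanglement (cf.\ \cite{BFT}). We use only formula (\ref{eq:EM}).

\begin{prop}\label{prop:super}
Let $\rho$ be a state on the tensor product of $n$ systems, each having
$k$ parties, and let $\rho_1,\ldots,\rho_n$ be its marginals on these
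systems. Then
\[
E_R(\rho)\geq\frac12\sum_{s=1}^nE_M(\rho_s)\,.
\]
In particular, $E_R^\infty\geq\frac12E_M$.
\end{prop}

\begin{proof}
For all states $\rho,\sigma$ and all $N>0$, we have
\begin{equation}\label{eq:variational}
D(\rho\|\sigma)\geq\Tr\rho\log N-\log\Tr\sigma N\,.
\end{equation}
Indeed, measuring in an eigenbasis of $N$ does not increase relative
entropy, and for probability vectors (\ref{eq:variational}) is Jensen's
inequality.

Take $N=N_1^{1/2}\otimes\cdots\otimes N_n^{1/2}$, with each $N_s>0$. If
$\sigma$ is separable, then Theorem \ref{th:main} gives
$\Tr\sigma N\leq\prod_sh(N_s)^{1/2}$. Also,
$\Tr\rho\log N=\frac12\sum_s\Tr\rho_s\log N_s$. Hence
\[
D(\rho\|\sigma)\geq\frac12\sum_{s=1}^n
\big(\Tr\rho_s\log N_s-\log h(N_s)\big)\,.
\]
Now optimize over $\sigma$ and $N_1,\ldots,N_n$.
\end{proof}

Piani \cite{Pia} and Brand\~ao, Christandl and Yard \cite{BCY} obtained
lower bounds for $E_R^\infty$ in terms of restricted classes of
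measurements. Converting those bounds to trace distance costs a factor
that depends on the dimension. The following bound has no such factor.

\begin{cor}\label{cor:faithful}
Let $\Delta(\rho):=\min_\sigma\frac12\|\rho-\sigma\|_1$, where $\sigma$
runs over the separable states. Then
$E_R^\infty(\rho)\geq\Delta(\rho)^2$. In particular, every bipartite
state satisfies $E_C(\rho)\geq\Delta(\rho)^2$.
\end{cor}

\begin{proof}
Write $\Delta=\Delta(\rho)$. By the minimax theorem, there is an operator
$0\leq Q\leq 1$ with $\Tr\rho Q-h(Q)=\Delta$. Apply Hoeffding's lemma to
the spectral distribution of $Q$ in a separable state $\sigma$. For
$\lambda\geq 0$ it gives
\[
\log\Tr\sigma e^{\lambda Q}\leq\lambda\Tr\sigma Q+\lambda^2/8
\leq\lambda h(Q)+\lambda^2/8\,.
\]
Taking $N=e^{\lambda Q}$ and $\lambda=4\Delta$ in (\ref{eq:EM}), we find
$E_M(\rho)\geq 2\Delta^2$. The assertions follow from Proposition
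\ref{prop:super} and (\ref{eq:cost}).
\end{proof}

Let $\alpha_d:=P_d/\Tr P_d$ be the antisymmetric state. It was shown in
\cite{CSW} that $E_C(\alpha_d)\geq\log\frac43$ and
$E_R^\infty(\alpha_d)\geq\frac12\log\frac43$. The next result improves
both estimates. Its upper bound is due to Vollbrecht and Werner
\cite{VW}.

\begin{cor}\label{cor:antisym}
For every $d\geq 2$ we have $E_C(\alpha_d)\geq\frac12\log 2$ and
\[
\frac12\log 2\leq E_R^\infty(\alpha_d)\leq\frac12\log\frac{2d}{d-1}\,.
\]
Thus $E_R^\infty(\alpha_d)\rightarrow\frac12\log 2$ as
$d\rightarrow\infty$, and the constant $1/2$ in Proposition
\ref{prop:super} is optimal.
\end{cor}

\begin{proof}
Take $N=P_d+\varepsilon(1-P_d)$ in (\ref{eq:EM}) and let
$\varepsilon\rightarrow 0$. This gives $E_M(\alpha_d)\geq\log 2$. Both
lower bounds now follow from Proposition \ref{prop:super} and
(\ref{eq:cost}).

For the upper bound, average the two-copy product state used in
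(\ref{eq:twocopy}) over conjugation by
$(U\otimes U)\otimes(U'\otimes U')$, where $U$ and $U'$ are independent
Haar unitaries. The resulting state $\sigma$ is separable. It is a linear
combination of the four tensor products of $P_d$ and $1-P_d$, and it
assigns probability $(d-1)/(2d)$ to $P_d\otimes P_d$. Hence
\[
D(\alpha_d\otimes\alpha_d\|\sigma)=\log\frac{2d}{d-1}\,,
\]
and subadditivity of $E_R$ completes the proof.
\end{proof}

We next apply Theorem \ref{th:main} to multilinear forms. Let $k\geq 2$
and let $u:H_1\times\cdots\times H_k\rightarrow\mathbb{C}$ be $k$-linear,
with its usual norm $\|u\|$. Let
\[
\widetilde{u}:H_1\otimes\cdots\otimes H_{k-1}\rightarrow H_k^*
\]
be the associated operator, where the domain carries the Hilbert tensor
norm. We regard $u^{\otimes n}$ as a $k$-linear form on the Hilbert
spaces $H_j^{\otimes n}$.

\begin{lemma}\label{lem:forms}
For every $n\geq 1$,
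$\ \|u^{\otimes n}\|\leq(\|u\|\,\|\widetilde{u}\|)^{n/2}$.
\end{lemma}

\begin{proof}
Put $M=\widetilde{u}^*\widetilde{u}$, an operator on a system with $k-1$
parties. Then $h(M)=\|u\|^2$ and
$h(M^{\otimes n})=\|u^{\otimes n}\|^2$. Since
$M^2\leq\|\widetilde{u}\|^2M$, we have
$h(M^2)\leq\|\widetilde{u}\|^2\|u\|^2$. Apply Theorem \ref{th:main}.
\end{proof}

A $k$-player \emph{XOR game} $G=(\pi,f)$ consists of a probability
distribution $\pi$ on a product $X_1\times\cdots\times X_k$ of finite sets
and a function $f$ from this product to $\{-1,1\}$. Let $\mu_j$ be the
marginal of $\pi$ on $X_j$. We may assume that it has full support. The
classical and entangled biases are
\begin{align*}
\beta(G)&:=\max\big|\E_\pi f(x)\,a_1(x_1)\cdots a_k(x_k)\big|\,,\\
\beta^*(G)&:=\sup\big\|\E_\pi f(x)\,A_1(x_1)\otimes\cdots\otimes A_k(x_k)\big\|\,.
\end{align*}
The maximum is over functions $a_j:X_j\rightarrow[-1,1]$. The supremum
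is over self-adjoint contractions $A_j(x_j)$ on finite dimensional
Hilbert spaces. The $n$-fold XOR repetition of $G$ is
$G^{\oplus n}:=(\pi^{\otimes n},f^{\otimes n})$.

\begin{theorem}\label{th:xor}
Let $k\geq 3$ and $K\geq 1$. Suppose that, for every $l\in[k]$, the
marginal of $\pi$ on $\prod_{j\neq l}X_j$ is at most
$K\bigotimes_{j\neq l}\mu_j$. Put
\[
\gamma:=\Big(K^{2k-1}\big(2^{k-1}\beta(G)\big)^{k-2}\Big)^{1/(4k-4)}.
\]
Then $\beta^*(G^{\oplus n})\leq\gamma^n$ for every $n\geq 1$. In
particular, a three-player game with pairwise independent questions
satisfies
\[
\beta(G)\geq\tfrac14\,\beta^*(G)^8\,.
\]
\end{theorem}

\begin{proof}
Consider the $k$-linear form
\[
u(a_1,\ldots,a_k):=\E_\pi f(x)\,a_1(x_1)\cdots a_k(x_k)
\]
on the complex spaces $L_2(\mu_j)$. We first show that
$\|u\|\,\|\widetilde{u}\|\leq\gamma^2$.

If $g$ is a function of $(x_1,\ldots,x_{k-1})$, then the Cauchy--Schwarz
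inequality and the hypothesis give
\[
|\E_\pi fga_k|\leq K^{1/2}\,
\|g\|_{L_2(\mu_1\otimes\cdots\otimes\mu_{k-1})}\|a_k\|_{L_2(\mu_k)}\,.
\]
Thus $\|\widetilde{u}\|\leq K^{1/2}$.

To estimate $\|u\|$, suppose first that $\|a_j\|_\infty\leq 1$ for all
$j$. After multiplying $a_1$ by a scalar of modulus one, we may assume
that $u(a_1,\ldots,a_k)\geq 0$. The real part of $a_1\cdots a_k$ is a
signed sum of $2^{k-1}$ products of real and imaginary parts. Hence, in
general,
\begin{equation}\label{eq:infty}
|u(a_1,\ldots,a_k)|\leq 2^{k-1}\beta(G)\prod_{j=1}^k\|a_j\|_\infty\,.
\end{equation}
Next let $r=k/(k-1)$. Writing
$\prod_j|a_j|=\prod_l\prod_{j\neq l}|a_j|^{1/(k-1)}$, we obtain from
H\"older's inequality and the hypothesis that
\begin{equation}\label{eq:young}
|u(a_1,\ldots,a_k)|\leq
\prod_{l=1}^k\Big(\E_\pi\prod_{j\neq l}|a_j|^r\Big)^{1/k}
\leq K\prod_{j=1}^k\|a_j\|_{L_r(\mu_j)}\,.
\end{equation}
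Set $\theta=k/(2k-2)$, so that $\theta/r=1/2$. The multilinear
Riesz--Thorin theorem (cf.\ \cite{BL}, Theorems 4.4.1 and 5.1.1), applied
to (\ref{eq:infty}) and (\ref{eq:young}), yields
\[
\|u\|\leq\big(2^{k-1}\beta(G)\big)^{1-\theta}K^\theta\,.
\]
Therefore $\|u\|\,\|\widetilde{u}\|\leq\gamma^2$. By Lemma
\ref{lem:forms},
\begin{equation}\label{eq:upowers}
\|u^{\otimes t}\|\leq\gamma^t\,,\quad t\geq 1\,.
\end{equation}

Now fix an entangled strategy for $G^{\oplus n}$, given by self-adjoint
contractions $A_j(y)$, $y\in X_j^n$, on spaces of dimensions $d_j$. Let
$Z$ be the self-adjoint operator whose norm is its bias. For $m\geq 1$,
define a function on $X_j^{2mn}$ by
\[
b_j(y_1,\ldots,y_{2m}):=\Tr\big(A_j(y_1)\cdots A_j(y_{2m})\big)\,,
\quad y_1,\ldots,y_{2m}\in X_j^n\,.
\]
Then $|b_j|\leq d_j$, so $b_j$ has norm at most $d_j$ in
$L_2(\mu_j)^{\otimes 2mn}$. Expanding $Z^{2m}$ and using
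(\ref{eq:upowers}), we get
\[
\|Z\|^{2m}\leq\Tr Z^{2m}=u^{\otimes 2mn}(b_1,\ldots,b_k)
\leq d_1\cdots d_k\,\gamma^{2mn}\,.
\]
Taking $2m$-th roots and letting $m\rightarrow\infty$ gives
$\|Z\|\leq\gamma^n$. The last assertion is the case $k=3$, $K=n=1$.
\end{proof}

\begin{rem}\rm
In a three-player line game, the questions are $x$, $x+y$ and $x+2y$,
where $x$ and $y$ are independent uniformly distributed vectors over a
finite field of odd characteristic. These questions are pairwise
independent. The lower bound for $\beta$ in \cite{BBBLL} uses the
inverse theorem for the Gowers norms and depends on the field. Theorem
\ref{th:xor} gives a polynomial bound that is uniform in the field. It
applies equally when the three questions are the row, the column and
the entry of a uniformly chosen cell in an arbitrary Latin square.

For general three-player games, Zhao, Wang and Huang \cite{ZWH} have
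shown that $\beta^*(G^{\oplus n})$ decays exponentially whenever
$\beta^*(G)<1$. Theorem \ref{th:xor} gives, for the games it covers with
$\gamma<1$, an explicit rate in terms of the classical bias of one copy.
We do not settle the question of Bri\"et and Vidick for unrestricted
question distributions.
\end{rem}

\end{document}
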